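\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[bookmarks=true]{hyperref}

\title{Heights on Cartan modular curves and a linear open image theorem for products of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Mp}{\operatorname{Mp}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\ord}{\operatorname{ord}}
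\newcommand{\Nm}{\mathrm{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}

\begin{document}
\maketitle

\begin{abstract}
Consider a product of pairwise geometrically non-isogenous elliptic curves without complex multiplication over a number field $K$. We show unconditionally that its mod~$p$ Galois image is as large as possible whenever $p>c(K)H$, where $H\geq1$ bounds the logarithmic heights of the $j$-invariants. In particular, the primes of congruence between two such curves are bounded linearly in the height. We also show that a non-cuspidal, non-CM point of $X_{ns}(p)(K)$ satisfies $H\gg_K p^{4/3}$. The proofs use Borcherds products in place of transcendence theory.
\end{abstract}

\section*{Introduction}

Let $E_1,\dots,E_m$ be elliptic curves over a number field $K$, without complex multiplication and pairwise non-isogenous over $\Qbar$. Serre \cite{Se72} proved that the Galois action on each $E_i[p]$ is surjective for every large prime $p$. By the work of Serre, Ribet and Faltings, these actions are moreover independent for large $p$, apart from their common determinant. How large $p$ has to be is a problem about rational points on modular curves: $X_0(p)$, the curves attached to Cartan groups and their normalizers, and the twists of $X(p)$. Serre's uniformity question and the Frey--Mazur conjecture ask for a bound depending only on $K$. The first of these is a main motivation for the explicit study of the non-split Cartan curves $X_{ns}(p)$, such as the one carried out in \cite{FG} for $p=11$ by means of Siegel functions.

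\vspace{2truemm}

Both questions are open, and the known bounds depend on the elliptic curves. Let $H$ be the maximum of $1$ and the logarithmic heights of their $j$-invariants. Under the Generalized Riemann Hypothesis, one has bounds which are essentially linear in the logarithm of the conductors \cite{Se81}, \cite{LV14b}, \cite{MaWa}, hence in $H$. The unconditional bounds in terms of $H$ come from transcendence theory. Masser and W\"ustholz \cite{MW} obtained a power of $H$. For a single curve, the exponent is $2$ in the Borel case, by Gaudron and R\'emond \cite{GR14}, and $1$ for normalizers of Cartan groups, by Le Fourn \cite{LF}. For products one has to resort to isogeny estimates in higher dimension, and the exponents are larger; see \cite{Lom}, \cite{GR23}.

\vspace{2truemm}

Our main result, Theorem \ref{main}, is that $p>c(K)H$ suffices, for any number of curves and with no hypothesis. In terms of the height, this is the strength previously known only under the Generalized Riemann Hypothesis. The essential new case is that of congruences: an isomorphism $E_1[p]\simeq E_2[p]$ of Galois modules forces $p\ll_K H$. We also lower the exponent from $2$ to $1$ on $X_0(p)$, and from $1$ to $3/4$ on $X_{ns}(p)$. We do not settle either uniformity problem, and on $X_{ns}^+(p)$ we only recover Le Fourn's exponent. Our constants are effective but, unlike those given by transcendence theory, they depend on $K$ and not just on its degree.

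\vspace{2truemm}

All the cases are treated in the same way. A small Galois image gives a Galois-stable line in a space $\Hom(E[p],E'[p])$. In Section \ref{lattice} we show how to realize such a line by an isogeny of small degree between the reductions of the curves modulo a prime. In Section \ref{product} we construct a holomorphic modular form, with integral coefficients and of controlled weight and size, which vanishes wherever there is such an isogeny. Evaluating it at the given point yields the height inequality of Section \ref{height}. The applications are in Section \ref{image}.

\vspace{2truemm}

Comparing the height of a point with its intersections with special divisors goes back to Gross and Zagier; for isogenies between reductions of two elliptic curves, the closest work is that of Charles \cite{Cha}. Our form is a Borcherds product \cite{Bo98}. We bound it through the positivity of Kudla's Green functions \cite{Ku}, written as theta lifts of truncated Poincar\'e series following Ehlen and Sankaran \cite{ES}. The point on which the argument turns is a sign in the Weil representation, recorded in (\ref{sign}). It provides a relation among special divisors all of whose coefficients are positive.

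\vspace{2truemm}

\section{The lattice attached to a line}\label{lattice}

Throughout, $p\geq5$ is a prime, $e(t):=e^{2\pi it}$ and $\zeta:=e(1/p^2)$. Implied constants are effective, and they are absolute unless a subscript indicates otherwise.

\vspace{2truemm}

We deal simultaneously with one elliptic curve and with a pair of them, so let $n\in\{1,2\}$. Let $M$ be the lattice of all integral $2\times2$ matrices if $n=2$, and of those having trace zero if $n=1$. The quadratic form $Q:=\det$ has signature $(n,2)$ on $M$. We write $(x,x'):=Q(x+x')-Q(x)-Q(x')$. To a line $\Lambda$ in $M/pM$ we attach its preimage $L$ in $M$. The dual lattice satisfies
$$L^\vee\subset p^{-1}M^\vee,\qquad\qquad |L^\vee/L|=(3-n)\,p^{2n+2}.$$

Let $\HH$ be the upper half-plane. We write $z=(z_1,z_2)$ for a point of $\HH^n$ and $\gamma=(\gamma_1,\gamma_2)$ for an element of $\SL_2(\Z)^n$, with the convention that both entries are equal if $n=1$, and we put $y_i:=\operatorname{Im}z_i$. The group $\SL_2(\Z)^n$ acts on $M$ by $x\mapsto\gamma_1x\gamma_2^{-1}$. Its subgroup $\Gamma(p^2)^n$ preserves $L$ and acts trivially on $L^\vee/L$. The symmetric domain of $L$ is identified with $\HH^n$ through the isotropic vector
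$$w(z):=\begin{pmatrix}z_1&-z_1z_2\\1&-z_2\end{pmatrix},\qquad
\big(x,w(z)\big)=z_1(x_{21}z_2+x_{22})-(x_{11}z_2+x_{12}).$$
For $Q(x)>0$, let $D_x$ be the divisor of $\HH^n$ given by $(x,w(z))=0$, that is, by $z_1=xz_2$. The vectors $x\in M$ with $z\in D_x$ are the matrices, in the bases $(z_i,1)$, of the isogenies
$$\C/(\Z z_1+\Z)\longrightarrow\C/(\Z z_2+\Z),$$
required to have trace zero if $n=1$. The degree of the isogeny is $Q(x)$.

\vspace{2truemm}

The next lemma produces isogenies of small degree in positive characteristic. Its proof is in the spirit of Kaneko's bound \cite{Kan} for endomorphisms of supersingular curves. The discriminant estimate in it is classical; we include the argument for completeness.

\begin{lemma}\label{short}
Let $\ell\neq p$ be a prime with $4\ell<p^2$, and let $\bar E_1,\bar E_2$ be elliptic curves over $\F_\ell$ with the same trace of Frobenius. Let $\Lambda\subset\Hom(\bar E_1[p],\bar E_2[p])$ be a line consisting of maps which commute with Frobenius. Then there is an isogeny $\bar E_1\to\bar E_2$ over $\F_\ell$, of degree at most $2p\sqrt\ell$, whose restriction to the $p$-torsion lies in $\Lambda$.
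\end{lemma}

\begin{proof}
Let $\pi_1,\pi_2$ be the Frobenius endomorphisms and $a$ their trace. Put $\bar\pi_i:=a-\pi_i$ and $D:=4\ell-a^2$, so that $0<D<p^2$. By Tate's theorem, $N:=\Hom_{\F_\ell}(\bar E_1,\bar E_2)$ has rank $2$ and, for every prime $r\neq\ell$, the module $N_r:=N\otimes\Z_r$ consists of the elements of $W:=\Hom(T_r\bar E_1,T_r\bar E_2)$ commuting with Frobenius. We claim that the discriminant $[N^\vee:N]$ of the degree form divides $D$.

For $r\neq\ell$, the degree is the restriction of the determinant on $W$, which is unimodular. Since $N_r$ is primitive in $W$, the orthogonal projection of $W$ to $N_r\otimes\Q_r$ is $N_r^\vee$. The operator $s(x):=\pi_2x-x\bar\pi_1$ is skew-adjoint and maps $W$ into $N_r$. On $N_r$ it is the composition with $\pi_1-\bar\pi_1$, which has determinant $D$. Hence $s$ kills $N_r^\perp$ and maps $N_r^\vee$ into $N_r$, which proves the claim at $r$.

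Now take a non-zero $x\in N$ of least degree. Both $x$ and its dual are separable, since otherwise one of them could be divided by a Frobenius endomorphism. So $\ell\nmid\deg x$. The sublattice $x\,\Z[\pi_1]$ has discriminant $(\deg x)^2D$, and the claim holds at $\ell$ too.

Since $p^2\nmid D$, Frobenius is not a scalar on $\bar E_1[p]$. The maps $\bar E_1[p]\to\bar E_2[p]$ commuting with it thus form a space of dimension at most $2$, which must be $N/pN$. So the preimage of $\Lambda$ in $N$ has index $p$ and discriminant at most $p^2D$. By the reduction theory of binary forms, it contains a non-zero element of degree at most $p\sqrt{D/3}\leq2p\sqrt\ell$.
\end{proof}

\vspace{2truemm}

\section{The Borcherds product attached to a line}\label{product}

In this section we fix a line $\Lambda$, its lattice $L$ and a real number $Z\geq1$, and we construct a modular form vanishing along $D_x$ for every $x\in L$ with $0<Q(x)\leq Z$. Put
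$$\kappa:=\frac{Z^{1+n/2}}{|L^\vee/L|^{1/2}}\,,\qquad\qquad B:=1+\frac{Z^{1+n/2}}{p^{n+1}}\ \geq\ 1+\kappa.$$
We begin by recalling what we need from \cite{Bo98}.

\vspace{2truemm}

Write $\tau=u+iv\in\HH$ and $q:=e(\tau)$. Let $\rho$ be the Weil representation of $\Mp_2(\Z)$ on the space with basis $\fe_\mu$, for $\mu\in L^\vee/L$. The usual generators, lying over $\tau\mapsto\tau+1$ and $\tau\mapsto-1/\tau$, act respectively by
$$\fe_\mu\longmapsto e(Q(\mu))\,\fe_\mu,\qquad\qquad
\fe_\mu\longmapsto\frac{e((2-n)/8)}{|L^\vee/L|^{1/2}}\sum_\nu e(-(\mu,\nu))\,\fe_\nu.$$
Let $G=\sum G_\mu\fe_\mu$ be any function on $\HH$, holomorphic or not, transforming with weight $1+n/2$ and type $\rho$. Since $i^{1+n/2}\,e((2-n)/8)=-1$, its transformation law at $\tau=iZ$ gives
\begin{equation}\label{sign}
G_0(i/Z)\,+\,\kappa\sum_\mu G_\mu(iZ)\,=\,0.
\end{equation}

Put $R(x,z):=|(x,w(z))|^2/(2y_1y_2)$. The Siegel theta function
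$$\theta(\tau,z):=v\sum_{x\in L^\vee}e^{-2\pi vR(x,z)}\,q^{Q(x)}\,\fe_x$$
has weight $n/2-1$ and type $\rho$ in $\tau$. By an \emph{input form} we mean a weakly holomorphic form $f=\sum c(m,\mu)\,q^m\fe_\mu$ of weight $1-n/2$ and type $\bar\rho$. It satisfies $c(m,-\mu)=c(m,\mu)$. By \cite{McG}, the space of input forms has a basis with integral coefficients. For $z$ outside the divisors $D_x$, the regularized theta lift of $f$ is
$$\Phi(z,f):=\lim_{T\to\infty}\left(\int_{\cF_T}\langle f,\theta\rangle\,\frac{du\,dv}{v^2}\,-\,c(0,0)\log T\right),$$
where $\langle f,\theta\rangle:=\sum f_\mu\theta_\mu$ and $\cF_T$ is the standard fundamental domain $\cF$ truncated at $v\leq T$.

\vspace{2truemm}

Suppose that $f$ has integral coefficients. By Theorem 13.3 in \cite{Bo98} together with \cite{Bo00}, after replacing $f$ by a positive multiple there is a meromorphic modular form $\Psi$ on $\HH^n$ for $\Gamma(p^2)^n$, of parallel weight $k_0:=c(0,0)/n$, with the following properties.
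\begin{itemize}
\item[(B1)] Its divisor is supported on the $D_x$, and its order along $D_x$ is the sum of $c(-Q(x'),x')$ over the positive multiples $x'\in L^\vee$ of $x$.
\item[(B2)] One has \,$\log\big(|\Psi(z)|\,(y_1\cdots y_n)^{k_0/2}\big)=-\Phi(z,f)/4+O(|k_0|)$.
\item[(B3)] Let $r\in\{1,p\}$ be the least positive integer such that $x_0:=\left(\begin{smallmatrix}0&r\\0&0\end{smallmatrix}\right)$ lies in $L$, and define $N\in\{1,p,p^2\}$ by $(L,x_0)=N\Z$. For $(y_1,\dots,y_n)$ large enough in a Weyl chamber,
$$\Psi(z)=a\,e(\alpha\cdot z)\prod_x\left(1-e\Big(\frac{x_{22}z_1-x_{11}z_2-x_{12}}{r}\Big)\right)^{c(-Q(x),\,x)}.$$
Here $\alpha\in\mathbb R^n$, the product runs over the upper triangular $x\in L^\vee$, taken modulo $\Z x_0$, such that $x_{22}y_1>x_{11}y_2$ on the chamber, and
$$|a|^2=r^{-c(0,0)}\prod_{0<\delta<N}\big(1-e(\delta/N)\big)^{c(0,\,\delta x_0/N)}.$$
\end{itemize}
The Weyl chambers are the open cones cut out by the finitely many lines $x_{22}y_1=x_{11}y_2$ with $x$ upper triangular, $Q(x)>0$ and $c(-Q(x),x)\neq0$. The power of $r$ in $|a|^2$ arises because \cite{Bo98} normalizes the isotropic vector to have product $1$ with $x_0$, whereas $(x_0,w(z))=-r$.

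\vspace{2truemm}

Finally, for $m\in Q(\mu)+\Z$ and $v_0>0$, we use the truncated Poincar\'e series of \cite{ES},
$$P_{m,\mu,v_0}:=\frac14\sum_{\gamma}\big(\mathbf 1_{v\geq v_0}\,q^{-m}\fe_\mu\big)\big|\gamma.$$
The sum runs over $\Mp_2(\Z)$ modulo the subgroup generated by the translation, and the action has weight $1-n/2$ and type $\bar\rho$. The sum is locally finite, and it equals $q^{-m}(\fe_\mu+\fe_{-\mu})/2$ for $v>\max(v_0,1/v_0)$.

\vspace{2truemm}

The first step is to convert the relation (\ref{sign}) into an input form.

\begin{lemma}\label{input}
For every $\varepsilon>0$, there are an input form $f$ with rational coefficients and a finite linear combination $P$, with non-negative coefficients, of the series $P_{m,\mu,v_0}$ with $v_0\in\{1/Z,Z\}$, such that{\rm:}
\begin{itemize}
\item[\rm(i)] $f-P$ decays exponentially at infinity, and \,$\int_\cF|f-P|\,v^{-1}du\,dv\leq\varepsilon${\rm;}
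\item[\rm(ii)] $c(-m,\mu)\geq0$ for all $m\geq0$, and $c(-m,0)\geq e^{-7}$ for all integers $0<m\leq Z${\rm;}
\item[\rm(iii)] $|c(0,0)-1-\kappa|\leq\varepsilon$, and $|c(0,\mu)-\kappa|\leq\varepsilon$ for all $\mu\neq0$ with $Q(\mu)\in\Z$.
\end{itemize}
\end{lemma}

\begin{proof}
For $A\geq2Z$, put $\omega(m):=\max(0,1-|m|/A)$ and
$$P_A:=\sum_{m\in\Z}\omega(m)\,e^{-2\pi m/Z}P_{m,0,1/Z}\ +\ \kappa\sum_\mu\sum_{m\in Q(\mu)+\Z}\omega(m)\,e^{-2\pi mZ}P_{m,\mu,Z}.$$
The distribution $\bar\partial P_A$ is a measure, caused by the jumps along the translates of the horocycles $v=1/Z$ and $v=Z$. On $v=v_0$ one has $e^{-2\pi mv_0}q^{-m}=e(-mu)$. So the jumps are the Fej\'er kernels $\sum_m\omega(m)\,e(-mu)$, which have $L^1$-norm at most $1$ on $[0,1]$. Let $G$ be continuous, of weight $1+n/2$ and type $\rho$. By unfolding and Fej\'er's theorem, the pairing of $\bar\partial P_A$ with $G$ tends to a constant multiple of the left-hand side of (\ref{sign}) as $A\to\infty$. Thus the measures $\bar\partial P_A$ have bounded mass, are supported on a fixed compact subset of the open modular curve, and tend weakly to zero.

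Take a torsion-free normal subgroup $\Gamma'$ of finite index in $\Mp_2(\Z)$ on which $\rho$ is trivial, and let $X'$ be the corresponding compact Riemann surface. By averaging test functions, the measures also tend weakly to zero on $X'$. The forms of weight $1-n/2$ for $\Gamma'$ which are $O(e^{2\pi m_0v})$ at every cusp are the sections of a line bundle on $X'$. Fix $m_0$ so large that this bundle has trivial $H^1$. Hodge theory then provides a right inverse of $\bar\partial$ whose kernel is smooth off the diagonal and bounded by a multiple of the inverse of the distance to it. Applying it componentwise, we get functions $g_A$ with $\bar\partial g_A=\bar\partial P_A$. The kernel is the sum of a continuous kernel and of one with arbitrarily small $L^1$-norm in each variable. Therefore $g_A\to0$ in $L^1(X')$, and also uniformly, as sections of the bundle, near the cusps.

After averaging over $\Mp_2(\Z)/\Gamma'$, we may assume that $g_A$ has type $\bar\rho$. The involution $g(\tau)\mapsto\overline{g(-\bar\tau)}$ preserves this type and fixes $P_A$, so we may also assume that it fixes $g_A$. Then $f_A:=P_A-g_A$ is an input form with real coefficients.

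For $v>Z$, the function $g_A$ is holomorphic. Its coefficients $b_A(m,\mu)$ at $q^{-m}\fe_\mu$ are real, vanish for $m>m_0$ and tend to zero as $A\to\infty$. Put
$$P'_A:=P_A-\sum_\mu\sum_{0\leq m\leq m_0}b_A(m,\mu)\,P_{m,\mu,Z}.$$
Then $f_A-P'_A$ decays exponentially, and $\int_\cF|f_A-P'_A|\,v^{-1}du\,dv\to0$. For large $A>m_0$, the coefficient of $P_{m,\mu,Z}$ in $P'_A$ is positive for every $0\leq m<A$. Hence the pair $(f_A,P'_A)$ satisfies (i)--(iii) with $\varepsilon/2$ in place of $\varepsilon$; for (ii), note that $e^{-2\pi}/2>e^{-7}$.

Fix such an $A$. Rational forms are dense in the finite-dimensional space of real input forms with $c(-m,\mu)=0$ for $m\geq A$. Take a rational $f$ close to $f_A$ in this space, and adjust the coefficients of the series $P_{m,\mu,Z}$ with $0\leq m<A$ in $P_A'$ so as to match its polar and constant terms. If $f$ is close enough to $f_A$, these coefficients stay positive and (i)--(iii) hold.
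\end{proof}

\vspace{1truemm}

Let $y_i^*$ denote the imaginary part of the point of $\cF$ equivalent to $z_i$.

\begin{lemma}\label{lift}
There is a positive $\varepsilon\leq p^{-2}$, depending only on $p$, such that every form $f$ as in {\rm Lemma \ref{input}} satisfies
$$\Phi(z,f)\,\geq\,-2B\log Z-y_1^*-y_2^*$$
for all $z$ outside the divisors $D_x$.
\end{lemma}

\begin{proof}
For $T>Z$ and $v_0\in\{1/Z,Z\}$, unfolding gives
$$\int_{\cF_T}\langle P_{m,\mu,v_0},\theta\rangle\,\frac{du\,dv}{v^2}
=\sum_{x\in\mu+L,\ Q(x)=m}\ \int_{v_0}^Te^{-2\pi vR(x,z)}\,\frac{dv}v.$$
Every term is non-negative, and the term $x=0$ is at least $\log T-\log Z$. The coefficients of the series $P_{0,0,v_0}$ in $P$ add up to $c(0,0)\leq2B$. Therefore
$$\Phi(z,f)\,\geq\,-2B\log Z-\varepsilon\,\sup_{\tau\in\cF}|\theta(\tau,z)|/v.$$
If $g_i\in\SL_2(\mathbb R)$ sends $\sqrt{-1}$ to $z_i$, then $2Q(x)+2R(x,z)=\|g_1^{-1}xg_2\|^2$, the sum of the squares of the entries. So the supremum is at most
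$$\sum_{x\in p^{-1}M^\vee}\exp\big(-\|g_1^{-1}xg_2\|^2\big).$$
This sum is invariant under $\SL_2(\Z)^n$, so we may take $z_i\in\cF$. Then $\|g_1^{-1}xg_2\|^2$ is comparable to
$$x_{11}^2\,\frac{y_2}{y_1}+x_{22}^2\,\frac{y_1}{y_2}+\frac{x_{12}^2}{y_1y_2}+x_{21}^2\,y_1y_2,$$
and the sum is $O_p(y_1+y_2)$. The result follows for $\varepsilon$ small in terms of $p$.
\end{proof}

\vspace{1truemm}

\begin{prop}\label{form}
There are positive integers $t$ and $k\ll tB$, and a non-zero holomorphic modular form $F$ of parallel weight $k$ for $\Gamma(p^2)^n$, with the following properties{\rm:}
\begin{itemize}
\item[\rm(a)] The zeros of $F$ lie on the divisors $D_x$. If $x\in L$ and $0<Q(x)\leq Z$, then $F$ vanishes along $D_x$ to order at least $e^{-7}t$.
\item[\rm(b)] For every $\gamma\in\SL_2(\Z)^n$, the Fourier coefficients of $F|\gamma$ lie in $\Z[\zeta]$.
\item[\rm(c)] For every $\sigma\in\Gal(\Q(\zeta)/\Q)$, the form $F^\sigma$ with conjugate coefficients satisfies
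$$\log\big(|F^\sigma(z)|\,(y_1\cdots y_n)^{k/2}\big)\,\leq\,O\big(tB\log(pZ)\big)\qquad\text{on }\HH^n.$$
\end{itemize}
\end{prop}

\begin{proof}
Take $f$ as in Lemma \ref{lift}. Let $\Psi$ be the Borcherds product of $tf$ for a sufficiently divisible $t$, and let $a$ be its constant in (B3). We have $\prod_\delta(1-e(\delta/N))=N$ and $\varepsilon N\leq1$, so Lemma \ref{input}\,(iii) gives
\begin{equation}\label{constant}
\big|\log|a|\big|\ll tB\log p,\qquad\qquad|a|^2\in\Q(\zeta),\qquad\qquad\big|\ord_p|a|^2\big|\ll tB.
\end{equation}
Here $\ord_p$ is the valuation at the unique prime of $\Q(\zeta)$ over $p$, with $\ord_pp=1$. Put
$$F_1:=a^{-1}\,\Psi\,\prod_{i=1}^n\Delta(z_i)^t,$$
which has weight $k=t\,c(0,0)/n+12t\ll tB$. By (B1) and Lemma \ref{input}\,(ii), it is holomorphic on $\HH^n$ and satisfies (a). Since $\log(|\Delta(z_i)|\,y_i^6)\leq-y_i^*+O(1)$, it follows from (B2), Lemma \ref{lift} and (\ref{constant}) that $F_1$ satisfies the bound in (c) for $\sigma=1$. In particular, it is holomorphic at the cusps. By (B3), its Fourier coefficients lie in $\Z[\zeta]$.

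\vspace{2truemm}

Let $L'$ be the lattice attached to another line, and suppose given an isometry from $L^\vee/L$ to $L'^\vee/L'$. It carries $f$ to an input form $f'$ for $L'$ which again satisfies Lemma \ref{input}. So everything above applies to $(L',f')$, and we may use the same $t$ for the finitely many such pairs. We make use of this twice.

\vspace{2truemm}

First, $\Psi|\gamma$ is a Borcherds product of this kind for $L'=\gamma^{-1}L$. If $a'$ is its constant, then $F_1|\gamma$ is $b:=a'/a$ times a series with coefficients in $\Z[\zeta]$, one of which is $1$. By the $q$-expansion principle, $F_1|\gamma$ has coefficients in $\Z[\zeta,1/p]$, so that $b$ lies in this ring. Complex conjugation fixes the prime over $p$. Hence $2\ord_pb=\ord_p(b\bar b)=O(tB)$ by (\ref{constant}). Thus $F:=p^\nu F_1$ satisfies (a) and (b) for some integer $0\leq\nu\ll tB$.

\vspace{2truemm}

Second, let $\sigma(\zeta)=\zeta^s$ and $ss'\equiv1\pmod{p^2}$. Multiplying $x_{12}$ by $s$ and $x_{21}$ by $s'$ defines an automorphism of $p^{-1}M^\vee/pM$ which preserves $M/pM$ and the form $Q$ modulo $\Z$. It carries $\Lambda$ to another line, with the same $r$, and induces an isometry as above. Let $F_1'$ be the form built from the resulting pair $(L',f')$. The infinite product in (B3) for this pair is the image under $\sigma$ of the one for $(L,f)$. So $F_1^\sigma/F_1'$ has the form $e(\alpha'\cdot z)$. Being invariant under $\Gamma(p^2)^n$, it equals $1$. The bound already proved for $F_1'$ now gives (c).
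\end{proof}

\vspace{1truemm}

\begin{rem}{\rm
We have no control over $t$, and none is needed: the order of vanishing, the weight and the logarithmic size of $F$ all scale with it. What matters is that $B$ stays bounded until $Z$ reaches $p^{4/3}$ if $n=1$, or $p^{3/2}$ if $n=2$.
}\end{rem}

\vspace{2truemm}

\section{The height inequality}\label{height}

Let $K\subset\C$ be a number field of degree $d$, with absolute Galois group $G_K$, and let $h$ be the absolute logarithmic Weil height. In each statement from now on, $H$ stands for the maximum of $1$ and the numbers $h(j(E))$, for the elliptic curves $E$ in that statement. We consider two settings.
\begin{itemize}
\item[$n=1$:] $E_1=E_2$ is an elliptic curve over $K$ without complex multiplication over $\Qbar$, and $\Lambda$ is a $G_K$-stable line of trace zero endomorphisms of $E_1[p]$.
\item[$n=2$:] $E_1,E_2$ are elliptic curves over $K$ which are not isogenous over $\Qbar$, and $\Lambda$ is a $G_K$-stable line in $\Hom(E_1[p],E_2[p])$.
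\end{itemize}
Let $\fl\nmid p$ be a prime of $K$ where the curves have good reductions $\bar E_1,\bar E_2$. We call $\fl$ \emph{$Z$-special} if, over the algebraic closure of the residue field, there is an isogeny $\bar E_1\to\bar E_2$ of degree at most $Z$, with trace zero if $n=1$, whose restriction to the $p$-torsion lies in $\Lambda$. Since $\Lambda$ is Galois-stable, this does not depend on the place of $\Qbar$ used to reduce the torsion points.

\begin{thm}\label{ineq}
In either setting, for every $Z\geq1$,
$$\sum_{\fl\ Z\text{\rm-special}}\log\Nm\fl\ \ll\ d\left(1+\frac{Z^{1+n/2}}{p^{n+1}}\right)\big(H+\log(pZ)\big).$$
\end{thm}

\begin{proof}
Let $Y$ be the moduli scheme over $\Z[\zeta,1/p]$ of elliptic curves with a basis of the $p^2$-torsion having Weil pairing $\zeta$. It is smooth, and $Y(\C)=\Gamma(p^2)\backslash\HH$ by means of the bases $(z/p^2,1/p^2)$. Put $K':=K(E_1[p^2],E_2[p^2])$. A choice of bases gives a point $\xi\in Y^n(K')$ and identifies $\Lambda$ with a line in $M/pM$. Take $F$, $t$, $k$ as in Proposition \ref{form} for this line, and put
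$$\varphi:=F^{12}\Big/\prod_{i=1}^n\Delta(z_i)^k,\qquad\qquad\beta:=\varphi(\xi).$$
The function $\varphi$ is defined over $\Q(\zeta)$, so $\beta\in K'$. By the hypothesis on the curves, $\xi$ is not in the image of any $D_x$. Hence $\beta\neq0$. We bound $\beta$ at every place.

\vspace{2truemm}

The functions $\varphi^\sigma|\gamma$, for $\sigma\in\Gal(\Q(\zeta)/\Q)$ and $\gamma\in\SL_2(\Z/p^2\Z)^n$, are the conjugates of $\varphi$ over $\Q(j(z_1),\dots,j(z_n))$. They are also the coefficientwise conjugates of the functions $\varphi|\gamma$. So they have Fourier coefficients in $\Z[\zeta]$, by (b), and poles of order at most $k$ in each $e(z_i)$. Their $m$-th elementary symmetric function is therefore a polynomial over $\Z$ in the $j(z_i)$, of degree at most $mk$ in each variable. It follows that $\varphi$ is regular on the scheme $Y^n$, and that at every finite place $v$ of $K'$
$$\log|\beta|_v\,\leq\,k\sum_{i=1}^n\log^+|j(E_i)|_v.$$

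Under any complex embedding of $K'$, the number $\beta$ goes to a value $\varphi^\sigma(z)$, where $j(z_i)$ is the image of $j(E_i)$. Since $-\log(|\Delta(z_i)|\,y_i^6)\leq\log^+|j(z_i)|+O(1)$, property (c) shows that at every infinite place
$$\log|\beta|_v\,\leq\,k\sum_{i=1}^n\log^+|j(E_i)|_v+O\big(tB\log(pZ)\big).$$

Now let $\fl$ be $Z$-special, of residue characteristic $\ell$. Let $\mathfrak L$ be a prime of $K'$ over it, and fix an isomorphism $\C\simeq\Qbar_\ell$ inducing $\mathfrak L$. The given isogeny $\bar E_1\to\bar E_2$ lifts to an isogeny between suitable lifts of $\bar E_1,\bar E_2$ over the integers of $\Qbar_\ell$, with equal source and target if $n=1$. For $n=1$ this is Deuring's lifting theorem. For $n=2$, factor it into isogenies of prime degree $r$ and lift them in turn, using that the moduli problem $\Gamma_0(r)$ is finite and flat \cite[Chapter 6]{KM}. The bases of the $p^2$-torsion lift as well, since $\ell\neq p$. We get a point $\xi'\in Y^n(\C)$ with the same reduction $\bar\xi$ as $\xi$. The matrix $x$ of the lifted isogeny satisfies $x\in L$ and $0<Q(x)\leq Z$, and $\xi'$ lies on the image of $D_x$.

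By (a), there is thus a prime divisor of the regular scheme $Y^n$ which passes through $\bar\xi$ and along which $\varphi$ vanishes to order at least $12e^{-7}t$. A local equation for this divisor at $\bar\xi$ has positive valuation at $\xi$. Therefore
$$\ord_{\mathfrak L}\beta\,\geq\,12e^{-7}t.$$
The extension $K'/K$ is unramified at $\fl$, so $\sum_{\mathfrak L\mid\fl}\log\Nm\mathfrak L=[K':K]\log\Nm\fl$. The product formula for $\beta$ now gives
$$\frac{12e^{-7}t}{d}\sum_{\fl\ Z\text{-special}}\log\Nm\fl\ \leq\ nkH+O\big(tB\log(pZ)\big).$$
Since $k\ll tB$, the result follows on dividing by $t$.
\end{proof}

\vspace{2truemm}

\section{The image of Galois}\label{image}

In this section we apply Theorem \ref{ineq} to each of the ways in which the Galois image can fail to be maximal. We first need a supply of primes.

\vspace{2truemm}

The hypotheses of the three propositions below are unchanged by quadratic twists. So, in their proofs, we replace each given curve, whose $j$-invariant is different from $0$ and $1728$, by its quadratic twist
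$$y^2+xy=x^3-\frac{36x+1}{j-1728}.$$
This curve has good reduction wherever $j$ and $j-1728$ are units, so its bad primes satisfy $\sum\log\Nm\fl\ll dH$. Call a prime $\fl$ of $K$ \emph{admissible} if its norm is a prime number $\ell\neq p$ and the curves under consideration have good reduction at $\fl$. By the prime ideal theorem, for $X$ larger than an effective constant depending on $K$,
\begin{equation}\label{primes}
\sum_{\fl\text{ admissible},\ \Nm\fl\leq X}\log\Nm\fl\ \geq\ X/2-O\big(d\,(H+\log p)\big).
\end{equation}
We may always assume that $p$ is large in terms of $K$, and a term $\log p$ in an upper bound for $p$ can be absorbed.

\begin{prop}\label{congruence}
Let $E_1,E_2$ be elliptic curves over $K$, not isogenous over $\Qbar$, with $j$-invariants different from $0$ and $1728$. If $E_1[p]\simeq E_2[p]\otimes\chi$ for some character $\chi\colon G_K\to\{\pm1\}$, then $p\ll_KH$.
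\end{prop}

\begin{proof}
The isomorphism spans a stable line $\Lambda$ in $\Hom(E_1[p],E_2[p])$. Let $\fl$ be admissible, of norm $\ell<p$. Both $E_i[p]$ are unramified at $\fl$, hence so is $\chi$. Replace $\bar E_2$ by its quadratic twist if $\chi$ is non-trivial on Frobenius. Then the maps in $\Lambda$ commute with Frobenius. The two traces of Frobenius are congruent modulo $p$, hence equal, because $4\sqrt\ell<p$. By Lemma \ref{short}, the prime $\fl$ is $Z$-special for $Z:=2p^{3/2}$. Since $Z^2/p^3=4$, Theorem \ref{ineq} and (\ref{primes}) give $p\ll d\,(H+\log p)$.
\end{proof}

\vspace{1truemm}

The second assertion in the next result is due to Le Fourn \cite{LF}, with a constant depending only on $d$. We give our proof of it because the same argument is needed in the Borel case.

\begin{prop}\label{cartan}
Let $E$ be an elliptic curve over $K$ without complex multiplication. If $G_K$ acts on $E[p]$ through a Cartan group, split or not, then $p\ll_KH^{3/4}$. If it acts through the normalizer of a Cartan group, then $p\ll_KH$.
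\end{prop}

\begin{proof}
The trace zero elements in the algebra spanned by the Cartan group form a stable line $\Lambda$. Let $\fl$ be admissible, of norm $\ell$, and let $\pi$ be the Frobenius endomorphism of $\bar E$, with trace $a$.

If $\pi$ acts through the Cartan group, then $2\pi-a$ has trace zero, has degree $4\ell-a^2>0$ and restricts to an element of $\Lambda$. So $\fl$ is $4\ell$-special. For the first assertion, take $Z:=p^{4/3}$ and $X:=Z/4$. Theorem \ref{ineq} and (\ref{primes}) give $p^{4/3}\ll d\,(H+\log p)$.

Suppose now that $\ell\leq p^2/16$ and that $\pi$ anticommutes with $\Lambda$, as happens when it acts through the normalizer but not through the Cartan group. Then $a\equiv0\pmod p$, so $a=0$. The quadratic twist of $\bar E$ is geometrically $\bar E$ with Frobenius $-\pi$, and it also has trace zero. Applying Lemma \ref{short} to $\bar E$ and this twist, we get a non-zero geometric endomorphism of $\bar E$, of degree at most $p^2$, which restricts to an element of $\Lambda$ and anticommutes with $\pi$. It is conjugate to its negative, so it has trace zero. Thus $\fl$ is $p^2$-special.

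In the normalizer case, all admissible primes of norm at most $p^2/16$ are therefore $p^2$-special. Theorem \ref{ineq} and (\ref{primes}) give $p^2\ll dp\,(H+\log p)$.
\end{proof}

\vspace{1truemm}

For the Borel case we use Momose's classification of isogeny characters, in the form given in Theorem 1 of \cite{LV14a}. For $p$ outside an effectively computable finite set depending on $K$, the character $\lambda$ by which $G_K$ acts on a stable subgroup $C\subset E[p]$ of order $p$ satisfies one of the following:
\begin{itemize}
\item[(M1)] $\lambda^{12}$ is the sixth power of the mod $p$ cyclotomic character.
\item[(M2)] There is an elliptic curve $A$ over $K$, with complex multiplication by an order of a field $K_0\subset K$, such that $\lambda^{12}=\psi^{12}$ for the reduction $\psi$ of one of the two characters of $T_pA\otimes\Qbar_p$.
\end{itemize}

\begin{prop}\label{borel}
Let $E$ be an elliptic curve over $K$ without complex multiplication. If $E$ has an isogeny of degree $p$ defined over $K$, then $p\ll_KH$.
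\end{prop}

\begin{proof}
Let $C$ be the kernel. For an admissible prime $\fl$, write $\ell$ for its norm, $a$ for the trace of Frobenius on $\bar E$ and $\lambda(\fl)$ for the value of $\lambda$ at Frobenius. So $a\equiv\lambda(\fl)+\ell/\lambda(\fl)\pmod p$.

\vspace{2truemm}

Assume (M1). Take the stable line $\Lambda:=\Hom(E[p]/C,C)$ of nilpotent endomorphisms, and $X:=\delta p^2$ for a constant $\delta\leq1/16$ to be chosen in terms of $d$. Frobenius acts on $\Lambda$ by $\eta:=\lambda(\fl)^2/\ell$, which is a sixth root of unity, and
$$a^2\equiv\ell\,(\eta+2+\eta^{-1})\pmod p.$$
If $\ell\leq X$ and $\eta=-1$, then $a=0$ and Frobenius anticommutes with $\Lambda$. So $\fl$ is $p^2$-special, as in the previous proof. If $\ell\leq X$ and $\eta\neq-1$, then $\ell$ is congruent to $a^2$, $a^2/3$ or $a^2/4$, with $0<|a|\leq2\sqrt X$. This leaves at most $6\sqrt X$ classes modulo $p$. By the Brun--Titchmarsh inequality, for $p\geq\delta^{-2}$ these primes contribute to (\ref{primes}) at most
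$$6d\sqrt X\,\frac{2X\log X}{(p-1)\log(X/p)}\ \ll\ d\sqrt\delta\,X.$$
Choose $\delta$ so that this is at most $X/4$. Theorem \ref{ineq} with $Z=p^2$ then gives $\delta p^2\ll dp\,(H+\log p)$.

\vspace{2truemm}

Assume (M2). Neither an isogeny nor a twist of $A$ changes $\psi^{12}$. So we may suppose that the endomorphism ring $\cO$ of $A$ is the maximal order of $K_0$, and that $A$ belongs to a finite set depending only on $K$. At a prime $\fl$ which is admissible for $E$ and $A$, the Frobenius of $\bar A$ is an element $\pi\in\cO$ of norm $\ell$, and $\psi(\fl)$ is its reduction modulo a fixed prime $\fp$ over $p$.

For large $p$, the prime $p$ splits in $K_0$. Indeed, $\psi^{12}$ takes values in $\F_p$, so an inert $p$ would divide $\pi^{12}-\bar\pi^{12}$ at a fixed ordinary prime of $A$, where this number is non-zero. We thus have a stable line
$$\Lambda:=\Hom\big(A[p]/\fp A[p],\,C\big)\subset\Hom(A[p],E[p]),$$
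and $A$ is not isogenous to $E$. Fix a prime $\mathfrak P$ of $K_0(\mu_{12})$ over $\fp$. For each admissible $\fl$ of norm $\ell<p$, there is $\eta\in\mu_{12}$ with
\begin{equation}\label{cong}
\lambda(\fl)\equiv\eta\pi,\qquad\quad a\equiv\eta\pi+\overline{\eta\pi}\pmod{\mathfrak P}.
\end{equation}
If $\eta\in K_0$, then $\eta$ is an automorphism of $\bar A$, and $\bar A$ has a twist with Frobenius $\eta\pi$. Its trace is $a$, since $4\sqrt\ell<p$, and the maps in $\Lambda$ from this twist to $\bar E$ commute with Frobenius. By Lemma \ref{short}, the prime $\fl$ is $2p^{3/2}$-special.

Let us count the primes for which (\ref{cong}) holds with a given $\eta\notin K_0$. Consider the linear map
$$\cO\times\Z\longrightarrow K_0(\mu_{12}),\qquad(\pi,a)\longmapsto a-\eta\pi-\overline{\eta\pi}.$$
Its kernel has rank at most $1$. Otherwise $\eta\pi+\overline{\eta\pi}$ would be rational for every $\pi\in K_0$, forcing $\eta\in K_0$. The preimage of $\mathfrak P$ is a lattice of rank $3$ and index at least $p$. A non-zero element of $\mathfrak P$ has norm at least $p$ and lies in a field of degree at most $8$. So the successive minima of this lattice satisfy
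$$\lambda_1\gg_K1,\qquad\lambda_2\gg_Kp^{1/8},\qquad\lambda_1\lambda_2\lambda_3\gg_Kp.$$
The number of its vectors of length $O(\sqrt p\,)$ is therefore $\ll\prod_i(1+\sqrt p/\lambda_i)\ll_Kp^{7/8}$. Each vector determines $\ell$, so these primes contribute $O_K(p^{7/8}\log p)$ to (\ref{primes}) with $X=p$. Theorem \ref{ineq} for the pair $(A,E)$, with $Z=2p^{3/2}$, gives $p\ll_KH+p^{7/8}\log p$.
\end{proof}

\vspace{1truemm}

\begin{thm}\label{main}
For every number field $K$ there is an effectively computable constant $c(K)$ with the following property. Let $E_1,\dots,E_m$ be elliptic curves over $K$ which, over $\Qbar$, have no complex multiplication and are pairwise non-isogenous. For every prime
$$p\,>\,c(K)\,\max\big\{1,\,h(j(E_1)),\dots,h(j(E_m))\big\},$$
the image of $G_K$ acting on $E_1[p]\times\dots\times E_m[p]$ is
$$\big\{(g_1,\dots,g_m)\in\GL_2(\F_p)^m\ \big|\ \det g_1=\dots=\det g_m\big\}.$$
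\end{thm}

\begin{proof}
We may assume that $p$ is unramified in $K$, so that the determinant is surjective. A subgroup of $\GL_2(\F_p)$ not containing $\SL_2(\F_p)$ lies in a Borel group, lies in the normalizer of a Cartan group, or has projective image $A_4$, $S_4$ or $A_5$; see Section 2 of \cite{Se72}. By a local argument of Serre, the last possibility does not occur for an elliptic curve over $K$ once $p$ exceeds an effective bound depending on $d$; see the introduction to \cite{Ma}. The other two are excluded by Propositions \ref{borel} and \ref{cartan}. So the action on each $E_i[p]$ is surjective.

By Lemme 8 in Section 6.2 of \cite{Se72}, the image on $E_i[p]\times E_{i'}[p]$, for $i\neq i'$, then consists of all pairs with equal determinants, unless $E_i[p]\simeq E_{i'}[p]\otimes\chi$ for a character $\chi$ with values in $\{\pm1\}$. This is excluded by Proposition \ref{congruence}. Hence the intersection of the full image with $\SL_2(\F_p)^m$ surjects onto every pair of factors. Since $\SL_2(\F_p)$ is perfect, Lemma 5.2.2 in \cite{Ri} shows that this intersection is all of $\SL_2(\F_p)^m$.
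\end{proof}

\vspace{1truemm}

Let us restate the three propositions in terms of modular curves. For an elliptic curve $E$ over $K$, let $X_E(p)$ be any of the twists of $X(p)$ classifying elliptic curves whose $p$-torsion is isomorphic to $E[p]$.

\begin{cor}
Let $j$ be the invariant of a non-cuspidal, non-CM point defined over $K$ on one of the following curves. Then
$$\max\{1,h(j)\}\ \gg_K\ \begin{cases}p^{4/3}&\text{on }X_{ns}(p),\\ p&\text{on }X_0(p).\end{cases}$$
If $E$ has no complex multiplication and the point lies on $X_E(p)$, then either it corresponds to a curve isogenous to $E$ over $\Qbar$, or \,$\max\{1,h(j),h(j(E))\}\gg_Kp$.
\end{cor}

\vspace{1truemm}

\begin{rem}{\rm
A non-cuspidal, non-CM rational point on $X_{ns}^+(p)$ lifts to $X_{ns}(p)$ over a quadratic field $K$, but this field varies with the point. The proof of Proposition \ref{cartan}, carried out over $\Q$, shows that for every $X\geq1$
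$$\sum_{\ell\leq X,\ \ell\text{ split in }K}\log\ell\ \ll\ \left(1+\frac{X^{3/2}}{p^2}\right)\big(H+\log(pX)\big),$$
with an absolute constant. So the exponent $4/3$ persists for this point as soon as a fixed positive proportion of the primes up to $p^{4/3}$ split in $K$. We are unable to exclude that nearly all of them are inert.
}\end{rem}

\vspace{6truemm}

\end{document}
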